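\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\conv}{\operatorname{conv}}

\title{Linear Memory Forces Quadratically Many\\ Linear Optimization Calls over Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conditional gradient methods that store a convex decomposition of their iterate can need memory quadratic in the dimension $n$. Garber and Meshi showed that, on certain structured polytopes, linear memory can be had without a worse convergence bound. We show that for general polytopes, saving a factor $n$ in memory costs a factor $n$ in calls to the linear optimization oracle. For deterministic algorithms we prove:
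\begin{enumerate}
\item With $O(n\log n)$ bits of memory, approximate projection onto an integer polytope with at most $3n$ vertices and polynomially bounded coordinates takes $\Omega(n^2)$ calls. With $O(n^2\log n)$ bits, $3n+1$ calls suffice.
\item More generally, projection onto a polytope to polynomially small or smaller error $\epsilon$, with $M$ bits, takes $\Omega(n^3\log(1/\epsilon)/M)$ calls, for all $M$ between linear and quadratic.
\end{enumerate}
The second bound also holds for minimizing Lipschitz convex functions with a first-order oracle. For near-linear memory, the best previous lower bound we know of for that problem is $\tilde\Omega(n^{8/5})$.

The main new ingredient is a way of masking the vertices created by a resisting oracle, so that the algorithm cannot use the oracle as extra memory.
\end{abstract}

\section{Introduction}

The conditional gradient (CG) method \cite{FW} reduces convex minimization over a polytope to a sequence of linear minimizations. Its appeal rests on two savings: it needs only a linear optimization oracle, and it stores only a few vectors. The first variants with a global linear rate \cite{GH,LJ} gave up the second saving. Like Wolfe's nearest-point algorithm \cite{Wolfe}, they keep a list of vertices, which in dimension $n$ may occupy $n^2$ numbers.

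Garber and Meshi \cite{GM} showed that the list is sometimes unnecessary. For polytopes $\{x\geq0,\ Ax=b\}$ with vertices in $\{0,1\}^n$, their decomposition-invariant method uses linear memory and has a convergence bound at least as good as those of its predecessors. They left general polytopes for future work. Bashiri and Zhang \cite{BZ} and, recently, Garber \cite{G26} removed the assumption on the vertices, using linear optimization over faces. The underlying question concerns all algorithms, and not a particular variant:
\begin{quote}
\emph{Over a general polytope, can the stored vertices be discarded without a substantial increase in the number of oracle calls?}
\end{quote}
The standard lower bounds for CG methods \cite{Jaggi,Lan} do not address this. They ignore memory, and they say nothing once the number of calls exceeds the dimension.

The analogous question for first-order oracles was posed by Woodworth and Srebro \cite{WS}. Cutting-plane methods minimize a Lipschitz convex function to inverse polynomial accuracy with $\tilde O(n)$ queries and $\tilde O(n^2)$ bits. Marsden, Sharan, Sidford and Valiant \cite{MSSV} proved that near-linear memory forces $\tilde\Omega(n^{4/3})$ queries. Blanchard, Zhang and Jaillet \cite{BZJ} and Chen and Peng \cite{CP} obtained superlinear bounds for all polynomially subquadratic amounts of memory. Menart, Nikolov and Shamir \cite{MNS} improved the exponents.

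Stronger bounds are known for feasibility problems with a separation oracle \cite{BZJ,B24}, including $\tilde\Omega(n^3/M)$ queries for $M$ bits. Such an oracle may return any violated constraint. A linear optimization oracle must return an exact minimizer, which leaves an adversary far less freedom, so those bounds do not carry over directly.

In this paper we answer the question negatively for deterministic algorithms. We exhibit polytopes on which $O(n)$ calls suffice if all vertices can be stored, while $\Omega(n^2/k)$ calls are needed if there is room for only $k$ of them. The objective is the known function $\frac12\|x\|^2$, and the algorithm may use arbitrary queries and unlimited computation. The same construction gives what is, to our knowledge, the first quadratic lower bound for linear-memory first-order convex optimization at inverse polynomial accuracy. Table \ref{tab} compares the bounds. Our proofs use none of the earlier results.

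\begin{table}[t]
\centering
\small
\begin{tabular}{|l|c|c|c|}
\hline
Paper & algorithms & queries with $M$ bits & $M=\tilde O(n)$\\ \hline
Marsden et al.\ \cite{MSSV} & randomized & $n^{8/3}/M^{4/3}$ & $n^{4/3}$\\ \hline
Blanchard et al.\ \cite{BZJ} & deterministic & $n^{5/3}/M^{1/3}$ & $n^{4/3}$\\ \hline
Chen \& Peng \cite{CP} & randomized & $n^{4/3}/M^{1/6}$ & $n^{7/6}$\\ \hline
Menart et al.\ \cite{MNS} & randomized & $n^2/M^{1/2}$ & $n^{3/2}$\\ \hline
Menart et al.\ \cite{MNS} & deterministic & $\min\{n^{8/5},\,n^{8/3}/M^{2/3}\}$ & $n^{8/5}$\\ \hline
This paper & deterministic & $n^3/M$ & $n^2$\\ \hline
\end{tabular}
\caption{Lower bounds for first-order convex optimization with subquadratic memory, omitting factors $n^{o(1)}$. Our bound is the largest for $M<n^{7/5}$. Above that value the deterministic bound of \cite{MNS} is larger.}
\label{tab}
\end{table}

\subsection{Organization of the paper}
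Section \ref{sec:prelim} fixes the model. Section \ref{sec:approach} explains the obstacle to a quadratic bound, presents our construction and states the main theorem. Section \ref{sec:analysis} proves it. Section \ref{sec:ext} extends it to higher accuracy and to first-order oracles.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix, and $\|\cdot\|_F$ for the Frobenius norm. Logarithms are to base 2. For a finite set $\mV\subset\R^n$ let
\[
\ell_\mV(c)=\min_{v\in\mV}v\cdot c .
\]

\begin{definition}
A \emph{linear optimization oracle} for a polytope $\mP$ is a fixed map that sends each $c\in\R^n$ to a point of $\arg\min_{v\in\mP}v\cdot c$.
\end{definition}

\begin{definition}
An \emph{$M$-bit algorithm} has a state in $\{0,1\}^M$, with a fixed initial value. Its $i$th query is an arbitrary function of $i$ and the state. Its next state is an arbitrary function of $i$, the state and the oracle's answer. After $T$ calls it outputs an arbitrary function of the state.
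\end{definition}

Thus algorithms are deterministic, and only the memory carried from one call to the next is counted. An algorithm must be correct for every oracle of the given instance.

\subsection{Setting}
We consider the problem
\[
\min_{x\in\mP}\ f(x):=\tfrac12\|x\|^2 ,
\]
where $\mP$ is accessible only through a linear optimization oracle. The minimizer $x^*$ is the point of $\mP$ with $x^*\cdot v\geq\|x^*\|^2$ for all $v\in\mP$. An algorithm has \emph{error} $\epsilon$ if its output $\hat x$ satisfies $\|\hat x-x^*\|\leq\epsilon$. We do not require $\hat x\in\mP$. Every feasible point with $f(\hat x)-f(x^*)\leq\epsilon^2/2$ has error $\epsilon$.

Let $\mC_n$ be the class of polytopes in $\R^n$ with at most $3n$ vertices, all of whose coordinates are integers of magnitude at most $n^{40}$.

\begin{observation}[quadratic memory]\label{obs:upper}
On $\mC_n$, the fully corrective CG method finds $x^*$ exactly with $O(n^2\log n)$ bits and at most $3n+1$ calls.
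\end{observation}
\begin{proof}
Since vertices have bounded integer coordinates, a small lexicographic perturbation of any query forces the answer to be a vertex that is optimal for the unperturbed query. Store all vertices seen. After an arbitrary first call, always query the minimum-norm point $x$ of their convex hull. If the answer is already stored, then $x\cdot v\geq\|x\|^2$ for all $v\in\mP$, so $x=x^*$. Otherwise a new vertex has been found.
\end{proof}

In the proofs $n$ exceeds a suitable absolute constant, and
\[
n=d+m+1,\qquad d=2N,\qquad m=14N
\]
for an integer $N$. Other dimensions are handled by padding the polytope with at most 15 zero coordinates. We use the parameters
\[
\tau=n^{-2},\quad \theta=n^{-3},\quad \sigma=\omega=n^{-6},\quad \eta=n^{-10},\quad \gamma=n^{-12},\quad \rho=s=n^{-14}.
\]
The exponents have not been optimized. We need one elementary fact on random matrices.

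\begin{lemma}[small singular values]\label{lem:sv}
Let $X$ be a $p\times q$ matrix of i.i.d.\ centered Gaussians of variance at least $1$, where $q\leq n$ and $p\geq q+2$. The probability that at least $r$ of its $q$ singular values are at most $\tau$ is at most $n^{-(p-q)r}$.
\end{lemma}
\begin{proof}
On this event $\|Xx\|\leq\tau\|x\|$ on the column space of some $q\times r$ matrix $Q$ of rank $r$. Choose a set $S$ of $r$ rows maximizing $|\det Q_S|$. The matrix $QQ_S^{-1}$ is the identity on the rows in $S$, and by Cramer's rule its entries lie in $[-1,1]$. Hence each column of $X$ indexed by $S$ is within $\tau\sqrt q\leq n^{-3/2}$ of the span of the columns outside $S$.

Fix $S$ and the columns outside it. Their span has codimension at least $p-q$, so these $r$ events are independent and each has probability at most $n^{-3(p-q)/2}$. A union bound over at most $n^r$ sets $S$ finishes the proof.
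\end{proof}

We fix an $N\times m$ matrix $\bar A$, with rows $\bar a_j$, such that
\begin{equation}\label{eq:Abar}
\begin{gathered}
\|\bar A\|_F\leq n,\ \text{ and deleting any $N$ columns of $\bar A$ leaves}\\
\text{a matrix whose $N$ singular values all exceed $\tau$.}
\end{gathered}
\end{equation}
By Markov's inequality and Lemma \ref{lem:sv}, a standard Gaussian matrix violates \eqref{eq:Abar} with probability at most $14/256+n^N n^{-12N}<1$. So $\bar A$ exists.

\section{Our Approach}\label{sec:approach}

We first describe the known template for memory lower bounds and the point at which it breaks down. We then give the modification that repairs it.

\subsection{Walls, chains, and the oracle as memory}

Write a query as $c=(u,y,t)\in\R^d\times\R^m\times\R$. The template of \cite{MSSV,BZJ}, translated to polytopes, has two parts. A family of long vertices, the \emph{walls}, encodes the rows of a random matrix $B$. These vertices hide the rest of the polytope unless $y\approx Bu$. Behind them lies a \emph{chain} of short vertices in the style of Nemirovski and Yudin \cite{NY}. Each is created during the run, nearly orthogonal to the earlier queries that passed the walls.

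To uncover $N$ chain vertices, the algorithm must approximate $Bu$ for about $N$ independent vectors $u$. During a short window of calls it sees only a small fraction of the rows of $B$. So a memory of $k$ vectors should allow only $O(k)$ such products per window, as in the time-space tradeoffs of Borodin and Cook \cite{BC}. With $N=\Theta(n)$ this suggests a bound of $n^2/k$ calls.

\paragraph{The leak.} This reasoning has a gap. The chain depends on past queries, and these depend on $B$. The algorithm can request old chain vertices again, so the adversary stores information on its behalf. The chain obeys about $N^2$ orthogonality relations. If they are charged as memory, they amount to quadratic memory when $N=\Theta(n)$, and no superlinear bound is left.

\subsection{A resisting oracle with masked vertices}

We add to each chain vertex a fresh random combination of the walls. This barely changes its value on queries with $y\approx Bu$, but it conceals whatever the vertex says about $B$.

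Let $B\in\R^{m\times d}$, $\Xi\in\R^{N\times m}$ and $Z\in\R^{N\times d}$ be independent standard Gaussian matrices, with rows $b_i$, $\xi_j$ and $\zeta_j$. Given unit vectors $z_j\in\R^d$, to be chosen during the run, put
\begin{equation}\label{eq:mask}
a_j=\bar a_j+\sigma\xi_j,\qquad h_j=B^\top a_j+\eta z_j+s\zeta_j\qquad(j\in[N]).
\end{equation}
The polytope is generated by the following $33N\leq3n$ points:
\begin{align*}
\text{guards:}\quad&(\pm e_i,\ 0,\ 1),&&i\in[d],\\
\text{walls:}\quad&(\pm b_i,\ \mp e_i,\ \rho),&&i\in[m],\\
\text{chain:}\quad&w_j=\omega\,\bigl(h_j,\ -a_j,\ -(N+1-j)\gamma\bigr),&&j\in[N].
\end{align*}
The set $\mV$ consists of these points, with each coordinate rounded to a nearest multiple of $n^{-22}$. For $c=(u,y,t)$ define the norm
\[
\nu(c)=\max\{|t|,\ \|u\|_\infty,\ \|Bu-y\|_\infty/\rho\}.
\]
A nonzero query is \emph{informative} if $\nu(c)\leq2t$. Every answer to a zero query is valid, and we treat such a query as the query $e_n$. The adversary is given in Algorithm \ref{alg}.

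\begin{algorithm}
\caption{Masked resisting oracle for $T_0$ queries}\label{alg}
\begin{algorithmic}[1]
\STATE draw $B$, and create the guards and walls
\STATE $W\gets\{0\}\subset\R^d$, $J\gets1$, $z_1\gets e_1$; draw $\xi_1,\zeta_1$ and create $w_1$
\FOR{each of the $T_0$ queries $c=(u,y,t)$}
\IF{$c$ is informative and $\operatorname{dist}(u/t,W)>\theta$}
\STATE call $c$ a \emph{record}; if $J=N$, abort
\STATE $W\gets W+\R u$, $J\gets J+1$
\STATE choose by a fixed rule a unit vector $z_J$ orthogonal to $W$ and to $z_1,\dots,z_{J-1}$
\STATE draw $\xi_J,\zeta_J$ and create $w_J$
\ENDIF
\STATE answer with the lexicographically smallest minimizer of $v\cdot c$ among the rounded points created so far
\ENDFOR
\STATE while $J<N$, increase $J$ and repeat lines 7 and 8
\end{algorithmic}
\end{algorithm}

Line 7 imposes at most $2(J-1)<d$ linear conditions, so $z_J$ exists. All $N$ chain points are created whether or not the adversary aborts. Moreover, $z_j$ is a function of $B$ and of the pairs $(a_i,h_i)$ with $i<j$. It is essential that $z_j$ is fixed before $\xi_j$ is drawn.

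This adversary yields our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\geq C$ and $n\log n\leq M\leq n^2\log n/C$. Every $M$-bit algorithm that has error $1$ on all polytopes in $\mC_n$ makes at least
\[
\frac{n^3\log n}{C\,M}
\]
calls to the linear optimization oracle.
\end{theorem}

Together with Observation \ref{obs:upper}, this gives the separation.

\begin{corollary}
On $\mC_n$, algorithms with $O(n\log n)$ bits need $\Omega(n^2)$ calls, whereas $O(n^2\log n)$ bits and $O(n)$ calls suffice.
\end{corollary}

Some remarks on the scope of the theorem:
\begin{itemize}
\item It covers every deterministic method that keeps $k$ vectors with $O(\log n)$ bits per entry, whatever its rules for queries, away steps, step sizes or discarding vertices. For $k$ up to a small constant times $n$, such a method needs $\Omega(n^2/k)$ calls.
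\item The product of memory and calls in Observation \ref{obs:upper} is $O(n^3\log n)$, which matches the product in the theorem. We do not show that $O(n^2)$ calls are attainable with linear memory on all of $\mC_n$.
\item The hard polytopes are not in the structured class of \cite{GM}. The theorem limits extensions of that work to general polytopes, and is not a lower bound for its original setting.
\item The hard polytope depends on the algorithm's queries. The corresponding question for randomized algorithms is not settled here.
\end{itemize}

\section{Analysis}\label{sec:analysis}

Fix an $M$-bit algorithm and set
\begin{equation}\label{eq:T0}
\kappa=\Bigl\lceil\frac{M}{N\log n}\Bigr\rceil+2,\qquad T_0=N\Bigl\lfloor\frac N{2\kappa}\Bigr\rfloor .
\end{equation}
In the range of Theorem \ref{thm:main}, with $C$ large, we have $2\kappa\leq N$ and $T_0=\Omega(n^3\log n/M)$.

Let $\mG$ be the event $\|B\|_F^2+\|\Xi\|_F^2+\|Z\|_F^2\leq n^2$. The left side has mean $44N^2$ and $n>16N$, so $\Pr[\mG]\geq3/4$. On $\mG$ we have $\|a_j\|\leq2n$ and $\|\zeta_j\|\leq n$, all points of $\mV$ have norm at most $2n$, and $\|c\|\leq n^2\nu(c)$ for every $c$. Rounding moves each point by at most $n^{-21}/4$.

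\subsection{Consistency of the answers of Algorithm \ref{alg}}

\begin{lemma}\label{lem:consistent}
Suppose that $\mG$ holds and the adversary does not abort. Then each answer is the lexicographically smallest minimizer over the final set $\mV$, and:
\begin{enumerate}
\item[(i)] each of the $T_0$ queries satisfies $\ell_\mV(c)\leq-n^{-22}\|c\|$;
\item[(ii)] some $c^*$ with last coordinate $1$ and $\|c^*\|\leq n$ satisfies $\ell_\mV(c^*)\geq n^{-17}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first work with the unrounded points. On a query $c=(u,y,t)$, the best guard has value $t-\|u\|_\infty$ and the best wall has value $\rho t-\|Bu-y\|_\infty$. The chain has values
\begin{equation}\label{eq:value}
w_j\cdot c=\omega\bigl(a_j\cdot(Bu-y)+(\eta z_j+s\zeta_j)\cdot u-(N+1-j)\gamma t\bigr).
\end{equation}
Let $c\neq0$ be a query, let $\nu=\nu(c)$, and let $J$ be the number of chain points when $c$ is answered. We claim that some point $v$ existing at that time satisfies
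\begin{equation}\label{eq:gap}
v\cdot c\leq\min\{0,\ w_{J+1}\cdot c,\ \dots,\ w_N\cdot c\}-\omega\gamma\nu/4 .
\end{equation}

Suppose $c$ is not informative, so $t<\nu/2$. Whichever of the three terms attains $\nu$, a guard or a wall has value at most $-\rho\nu/2$. On the other hand, for all $j$,
\[
|w_j\cdot c|\leq\omega\nu\bigl(2n^{3/2}\rho+(\eta+sn)\sqrt n+n\gamma\bigr)\leq n^{-15}\nu\leq\rho\nu/4 .
\]
Since $\rho\geq\omega\gamma$, this gives \eqref{eq:gap}.

Suppose $c$ is informative, and scale it so that $t=1$. Then $\nu\leq2$ and $\|u\|\leq2\sqrt d\leq\sqrt n$. When $c$ is answered, $u$ is within $\theta$ of $W$, and every $z_j$ with $j\geq J$ is orthogonal to this $W$. Therefore, for $j\geq J$,
\[
|a_j\cdot(Bu-y)+(\eta z_j+s\zeta_j)\cdot u|\leq4n^{3/2}\rho+\eta\theta+sn^{3/2}\leq\gamma/4 .
\]
By \eqref{eq:value}, $w_J\cdot c$ is at least $\omega\gamma/2$ below both $0$ and every later chain value. So \eqref{eq:gap} holds with $v=w_J$.

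The gap in \eqref{eq:gap} is at least $n^{-21}\|c\|$, and rounding preserves at least half of it. Hence points created later are never minimizers for $c$, and (i) holds.

For (ii), let $u^*=\frac1{2\sqrt N}\sum_jz_j$ and $c^*=(u^*,Bu^*,1)$. The $z_j$ are orthonormal, so $\|u^*\|=1/2$ and $\|c^*\|\leq n$. On $c^*$ the guards have value at least $1/2$, the walls have value $\rho$, and
\[
w_j\cdot c^*\geq\omega\Bigl(\frac{\eta}{2\sqrt N}-\frac{sn}2-N\gamma\Bigr)\geq2n^{-17}.
\]
Rounding changes these values by less than $n^{-20}$.
\end{proof}

\subsection{Bounding what the masked vertices reveal}

A \emph{guess} is a $\kappa$-dimensional subspace $E\subset\R^d$ together with a linear map $\Gamma:E\to\R^m$. It is \emph{correct} if
\[
\|Bx-\Gamma x\|\leq\tfrac\tau2\|x\|\qquad\text{for all }x\in E .
\]
The next lemma is the core of the proof. It says that the entire chain, together with $N$ rows of $B$, is of little help in making a correct guess. This holds even if the vectors $z_j$ are chosen deliberately to convey information about $B$.

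The use of a fresh random linear combination of a key as a mask is familiar from bounded-storage encryption \cite{Raz}. The proof is a collision argument in the spirit of the leftover hash lemma \cite{ILL}. The difficulty here is that the messages $z_j$ depend on the key $B$.

\begin{lemma}[masking]\label{lem:mask}
In \eqref{eq:mask}, let each $z_j$ be any measurable function of $B$ and $(a_i,h_i)_{i<j}$ with $\|z_j\|\leq1$. Fix $I\subset[m]$ with $|I|=N$. For any guess computed measurably from $(b_i)_{i\in I}$ and $(a_j,h_j)_{j\in[N]}$,
\[
\Pr[\mG\text{ holds and the guess is correct}]\leq n^{-2N\kappa}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: conditioning.} Let $A$ be the matrix with rows $a_j$. Rotate the coordinates of $\R^m$ outside $I$, by a rotation depending only on $\bar A$ and $I$, so that all $\bar a_j$ vanish on the last $12N$ of them. This preserves the Gaussian laws.

Split the rows of $B$ into the block $B_0$ indexed by $I$, a block $B_1$ of $N$ rows, and the last block $B_2$ of $12N$ rows. Split the columns of $A$ and $\Xi$ in the same way. Then $A_2=\sigma\Xi_2$.

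Condition on $B_0,\Xi_0,\Xi_1$, and let $P$ be the conditional probability of the event in the lemma. If $\|\Xi_1\|_F>n$ then $P=0$. Otherwise \eqref{eq:Abar} gives $\|A_1^{-1}\|\leq(\tau-\sigma n)^{-1}\leq2n^2$. The matrix $G=A_1B_1$, with rows $g_j$, is independent of $B_2$ and has density
\[
p(G)\propto\exp\bigl(-\tfrac12\|A_1^{-1}G\|_F^2\bigr).
\]
Subtract the known contribution of $B_0$ from each $h_j$. For the rest of this proof, write $\xi_j$ for the rows of $\Xi_2$. Then
\[
h_j=g_j+\sigma B_2^\top\xi_j+\eta z_j+s\zeta_j .
\]
Let $H$ be the matrix with rows $h_j$. The unknown is now $K=(G,B_2)$, and the guess is a function of $(\Xi_2,H)$.

Let $\varphi$ be the standard Gaussian density and $\varphi_\Sigma$ the density of $\mathcal N(0,\Sigma)$. Given $K$, the pair $(\Xi_2,H)$ has density $\varphi(\Xi_2)L_K(\Xi_2,H)$, where
\[
L_K=\prod_{j=1}^N\varphi_{s^2\mathrm{Id}}\bigl(h_j-g_j-\sigma B_2^\top\xi_j-\eta z_j\bigr)
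\]
and $z_j$ is a function of $K$ and $(\xi_i,h_i)_{i<j}$.

\emph{Step 2: two independent copies.} The triple $(K,\Xi_2,H)$ determines $B$ and $Z$. Let $\chi_K(\Xi_2,H)$ indicate that $\mG$ holds and the guess is correct. Then $P=\int\varphi(\Xi_2)\,\E_K[\chi_KL_K]\,d\Xi_2\,dH$. Apply the Cauchy--Schwarz inequality with respect to the probability density $\varphi(\Xi_2)p(H)$. With $K'=(G',B_2')$ an independent copy of $K$, we get
\[
P^2\leq\E_{K,K'}\int\varphi(\Xi_2)\,\frac{\chi_K\chi_{K'}L_KL_{K'}}{p(H)}\,d\Xi_2\,dH .
\]
The condition $\chi_K\chi_{K'}=1$ has two consequences.

First, the same guess is correct for both copies. So $\Delta=B_2-B_2'$ satisfies $\|\Delta x\|\leq\tau\|x\|$ on a $\kappa$-dimensional subspace. If $r(\Delta)$ denotes the number of singular values of $\Delta$ that are at most $\tau$, then $r(\Delta)\geq\kappa$.

Second, $\mG$ holds for the second copy. So $\|A_1^{-1}G'\|_F\leq n$ and
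\[
\|H-G'\|_F\leq\sigma n^2+\eta\sqrt N+sn\leq2n^{-4}.
\]
Hence $\|A_1^{-1}(H-G')\|_F\leq4n^{-2}$, which gives $p(G')/p(H)\leq e^{5/n}\leq2$.

Combining the two,
\begin{equation}\label{eq:second}
P^2\leq2\,\E_{K,K'}\Bigl[\frac{\mathbf 1\{r(\Delta)\geq\kappa\}}{p(G')}\int\varphi(\Xi_2)L_KL_{K'}\,d\Xi_2\,dH\Bigr].
\end{equation}

\emph{Step 3: integrating backwards.} Fix $K,K'$. Let $\Sigma=\sigma^2\Delta^\top\Delta+2s^2\mathrm{Id}$, and define
\[
\psi(x)=\sup_{\|e\|\leq2\eta}\varphi_\Sigma(x+e).
\]
Let $z_N$ and $z_N'$ be the last messages in $L_K$ and $L_{K'}$. Neither depends on $(\xi_N,h_N)$. Integrating the last factors over $h_N$ and then over $\xi_N$ is therefore a Gaussian convolution. Its value is
\[
\varphi_\Sigma\bigl(g_N-g_N'+\eta(z_N-z_N')\bigr)\leq\psi(g_N-g_N').
\]
The right side does not depend on any remaining variable of integration. We can thus repeat the step for $j=N-1,\dots,1$. The integral in \eqref{eq:second} is at most $\prod_j\psi(g_j-g_j')$.

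The function $\psi$ depends only on $\Delta$, and $G'$ has density $p$ and is independent of $(G,\Delta)$. Taking the expectation over $G'$ cancels the factor $1/p(G')$ and leaves
\begin{equation}\label{eq:psi}
P^2\leq2\,\E_\Delta\Bigl[\mathbf 1\{r(\Delta)\geq\kappa\}\Bigl(\int\psi\Bigr)^N\Bigr].
\end{equation}

\emph{Step 4: summing over $r(\Delta)$.} Let $\lambda_1^2,\dots,\lambda_d^2$ be the eigenvalues of $\Sigma$, with $\lambda_i>0$. In an eigenbasis, enlarge the ball in the definition of $\psi$ to the cube $[-2\eta,2\eta]^d$. This gives
\[
\int\psi\leq\prod_{i=1}^d\Bigl(1+\frac{4\eta}{\sqrt{2\pi}\,\lambda_i}\Bigr)\leq\prod_{i=1}^d\Bigl(1+\frac{2\eta}{\lambda_i}\Bigr).
\]
Every $\lambda_i$ is at least $s$, and all but $r(\Delta)$ of them are at least $\sigma\tau$. Therefore
\[
\Bigl(\int\psi\Bigr)^N\leq(1+2n^{-2})^{dN}(1+2n^4)^{Nr(\Delta)}\leq2\,n^{5Nr(\Delta)} .
\]
The matrix $\Delta$ is $12N\times2N$ with i.i.d.\ $\mathcal N(0,2)$ entries. By Lemma \ref{lem:sv}, $\Pr[r(\Delta)\geq r]\leq n^{-10Nr}$. So \eqref{eq:psi} gives
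\[
P^2\leq4\sum_{r\geq\kappa}n^{-5Nr}\leq n^{-4N\kappa}.\qedhere
\]
\end{proof}

\subsection{Bounding the number of records}

We now show that many records within a short window yield a correct guess. The passage from successive distances to singular values below has a counterpart in \cite{MSSV}.

\begin{lemma}\label{lem:abort}
The probability that $\mG$ holds and the adversary aborts is less than $1/2$.
\end{lemma}
\begin{proof}
Divide the $T_0$ calls into $\lfloor N/(2\kappa)\rfloor$ windows of $N$ calls. An abort happens at the $N$th record, so some window then contains at least $2\kappa$ records.

Scale $2\kappa$ of these records to have $t=1$. Collect their $u$-parts and $y$-parts as the columns of matrices $U$ and $Y$. Since records are informative, $\|U\|\leq n$ and $\|BU-Y\|\leq\rho n$.

Each column of $U$ is at distance more than $\theta$ from the span of the preceding ones. So the product of the $2\kappa$ singular values of $U$ is at least $\theta^{2\kappa}$. Each is at most $n$, and hence the $\kappa$th largest is at least $\theta^2/n=n^{-7}$.

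Let $E$ be the span of the top $\kappa$ left singular vectors of $U$, and let $\Gamma=YU^+$, where $U^+$ is the pseudoinverse. For $x\in E$,
\[
\|Bx-\Gamma x\|=\|(BU-Y)U^+x\|\leq\rho n\cdot n^7\|x\|\leq\tfrac\tau2\|x\| .
\]
So $(E,\Gamma)$ is a correct guess.

Define a \emph{script} to consist of a window, a state in $\{0,1\}^M$, a list of $N$ names of guards, walls or chain points, and a set of $2\kappa$ positions in the window. A fixed script defines a guess as follows. Run the algorithm from the given state through the window, supplying the named rounded points as answers. Then form $(E,\Gamma)$ as above from the queries at the given positions. If this is impossible, make an arbitrary fixed guess.

This procedure uses only the pairs $(a_j,h_j)$ and at most $N$ rows of $B$, whose indices are fixed by the script. Lemma \ref{lem:mask} therefore applies to it. All maps involved are measurable, because there are finitely many states and the answers lie on a grid.

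If the adversary aborts, a script describing the actual run in the window above produces a correct guess. (Answers after the abort are filled in arbitrarily.) There are at most $N\cdot2^M(3n)^N2^N$ scripts. By \eqref{eq:T0}, $n^{-2N\kappa}\leq2^{-M}n^{-2N}$. The probability in question is thus at most $N(6/n)^N<1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
By Lemma \ref{lem:abort} and $\Pr[\mG]\geq3/4$, some outcome satisfies the hypotheses of Lemma \ref{lem:consistent}. So for every $M$-bit algorithm there is a fixed set $\mV$, with the lexicographic oracle, for which (i) and (ii) hold.

Suppose an $M$-bit algorithm has error 1 on $\mC_n$ and makes $T<T_0$ calls. Modify it to multiply each answer by $n^{38}$ before processing it, and to divide its output by $n^{38}$. Then let it repeat this output $\hat x$ as a query until $T_0$ calls have been made.

Take the set $\mV$ for the modified algorithm, and let $x^*$ be the minimum-norm point of $\conv\mV$. The polytope $n^{38}\conv\mV$ belongs to $\mC_n$, so $\|\hat x-x^*\|\leq n^{-38}$. By (ii), $\|x^*\|\geq c^*\cdot x^*/\|c^*\|\geq n^{-18}$. Hence, for all $v\in\mV$,
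\[
\hat x\cdot v\geq\|x^*\|^2-2n\cdot n^{-38}>0 .
\]
This contradicts (i). Therefore $T\geq T_0=\Omega(n^3\log n/M)$.
\end{proof}

\section{Extensions}\label{sec:ext}

We give two extensions: the dependence on the accuracy, and the transfer to first-order oracles.

\subsection{Higher accuracy}

Nesting copies of the construction multiplies the bound by the number of scales. This limits the linear rate that a given amount of memory can support.

\begin{theorem}\label{thm:eps}
Let $n$ and $M$ be as in Theorem \ref{thm:main}, and let $0<\epsilon\leq n^{-107}$. Every $M$-bit algorithm that has error $\epsilon$ on all polytopes in the unit ball makes $\Omega(n^3\log(1/\epsilon)/M)$ calls.
\end{theorem}
\begin{proof}
We prove the following claim by induction on $i\geq1$. For every $M$-bit algorithm there are a finite set $\mV$ of points of norm at most $2n$, and an oracle for $\conv\mV$, such that:
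\begin{enumerate}
\item[(a)] the first $iT_0$ queries satisfy $\ell_\mV(c)\leq0$;
\item[(b)] some $c$ with last coordinate 1 and $\|c\|\leq2n$ satisfies $\ell_\mV(c)\geq n^{-50i}$.
\end{enumerate}
Section \ref{sec:analysis} gives the case $i=1$.

For the step from $i$ to $i+1$, let $\mV_1$ and $c^*$ be given by Section \ref{sec:analysis} for the first $T_0$ calls. For $(q,t)\in\R^{n-1}\times\R$ define the linear maps
\[
\Lambda(q,t)=t\,c^*+n^{-20}(q,0),\qquad R=n^{-50}(\Lambda^{-1})^\top .
\]
The map $\Lambda$ preserves the last coordinate and is invertible, with $\|\Lambda^{-1}\|\leq2n^{21}$.

Define an auxiliary algorithm, which starts from the state reached after the first $T_0$ calls. When the original algorithm asks $c$, it asks $\Lambda^{-1}c$ and receives some $v'$. It then passes to the original algorithm the better, for $c$, of $Rv'$ and the answer of the oracle of $\mV_1$, preferring the latter in a tie. Since $\mV_1$ and $\Lambda$ are fixed, this is an $M$-bit algorithm.

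Let $\mV'$ and $c'$ be given by the induction hypothesis for the auxiliary algorithm. Put $\mV=\mV_1\cup R\mV'$, with the oracle just described.

The points of $R\mV'$ have norm less than $n^{-22}$. By Lemma \ref{lem:consistent}(i) they do not change the first $T_0$ answers, and those queries satisfy (a). The next $iT_0$ queries satisfy $\ell_\mV(c)\leq n^{-50}\ell_{\mV'}(\Lambda^{-1}c)\leq0$.

For (b), the vector $\Lambda c'$ has last coordinate 1 and lies within $2n^{-19}$ of $c^*$. So its norm is at most $2n$. Its value is at least $n^{-17}-4n^{-18}$ on $\mV_1$ and at least $n^{-50(i+1)}$ on $R\mV'$. This proves the claim.

Now take $i=\lfloor\log(1/\epsilon)/(107\log n)\rfloor\geq1$. Suppose the algorithm makes fewer than $iT_0$ calls, and treat its output $\hat x$ as a further query. The polytope $\mP=\frac1{2n}\conv\mV$ lies in the unit ball, and (b) gives
\begin{equation}\label{eq:dist}
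\|x^*\|\geq n^{-50i}/(4n^2)\geq n^{-53i}>\sqrt\epsilon .
\end{equation}
Error $\epsilon$ would imply $\hat x\cdot v\geq\|x^*\|^2-\epsilon>0$ for all $v\in\mP$, contrary to (a). Hence at least $iT_0=\Omega(n^3\log(1/\epsilon)/M)$ calls are made.
\end{proof}

\subsection{First-order convex optimization}

In the setting of \cite{WS}, the algorithm queries points of the unit ball and receives the value and a subgradient of an unknown 1-Lipschitz convex function $F$. It must output a point of the ball whose value is within $\epsilon$ of the minimum.

\begin{corollary}
For $n,M,\epsilon$ as in Theorem \ref{thm:eps}, every $M$-bit algorithm for this problem makes $\Omega(n^3\log(1/\epsilon)/M)$ queries. In particular, for fixed $\delta\in(0,1)$ and $\epsilon=n^{-107}$, memory $n^{2-\delta}$ forces $\Omega(n^{1+\delta})$ queries, and memory $O(n\log n)$ forces $\Omega(n^2)$ queries.
\end{corollary}
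\begin{proof}
For a polytope $\mP$ in the unit ball, the function $F(c)=-\min_{v\in\mP}v\cdot c$ is convex and 1-Lipschitz. An answer $v$ of the linear optimization oracle at $c$ provides the value $-v\cdot c$ and the subgradient $-v$. So a first-order algorithm can be run with the linear optimization oracle and the same memory.

Take $i$ and $\mP$ from the proof of Theorem \ref{thm:eps}, again treating the output as a query. If fewer than $iT_0$ queries are made, the output has $F\geq0$ by (a). But by \eqref{eq:dist}, $F(x^*/\|x^*\|)=-\|x^*\|<-\epsilon$.
\end{proof}

\end{document}
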